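# Euler systems for unitary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal K$ be an imaginary quadratic field and $p$ an odd prime that splits in $\mathcal K$. For every $n\ge2$ we construct an Euler system, over the ray class fields of $\mathcal K$, for Galois representations in the middle cohomology of the Shimura varieties of $U(n-1,1)$. We prove an explicit reciprocity law expressing its dual exponentials by critical values of the standard $L$-function. Nothing is assumed about the local component at $p$ or the residual representation. The classes come from the Eisenstein series of the doubling method.

## 1. Introduction

This paper constructs Euler systems for unitary groups of arbitrary rank and proves an explicit reciprocity law for them. Eischen, Harris, Li and Skinner [EHLS] obtained $p$-adic $L$-functions by restricting an Eisenstein measure from $U(n,n)$ to $U(V)\times U(-V)$. We show that, when $V$ has signature $(n-1,1)$, such a restriction is the dual exponential of a system of global Galois cohomology classes.

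### 1.1. About the problem

According to conjectures of Kato and Perrin-Riou, the critical $L$-values of a motive come from *zeta elements* in global Galois cohomology. Elliptic units and Kato's classes for modular forms are the basic examples. Zeta elements should exist whether or not the motive is ordinary, and they bound its Selmer groups.

Let $\pi$ be a cuspidal representation of $U(n-1,1)$ in the holomorphic discrete series, with cuspidal base change $\Pi$ to $GL(n)_{\mathcal K}$. After a twist, its weight is a pair $(k,\kappa)$ with $k\ge n$ and $\kappa$ a partition. Let $V_\pi$ be the Galois representation that it cuts out in the middle cohomology, and let $\theta$ be a Hecke character with $\theta_\infty(z)=z^{-k}$. Write $p=\mathfrak p\bar{\mathfrak p}$.

Main Theorem 5.4.1 provides an Euler system $z$ for $V_\pi\otimes\hat\theta^{-1}$ over the fields $\mathcal K(\mathfrak m\mathfrak p^r)$. For all characters $\eta$ of their Galois groups, it satisfies
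$$\langle\exp^*_{\mathfrak p}z(\eta),\varphi\rangle=\Omega\cdot\mathcal E(\eta)\cdot L^{Sp\mathfrak m}\big(\tfrac{n+1}2,\Pi^\vee\otimes\theta\eta\big).$$
Here $\varphi\in\pi$, the constant $\Omega$ is non-zero, and $\mathcal E(\eta)$ is an elementary factor that is non-zero whenever $\eta$ is wildly ramified at $\mathfrak p$.

If $k>n$, this shows unconditionally that the Euler system is non-zero. If $k=n$, the $L$-value is central, and we deduce cases of the Bloch–Kato conjecture in which $\pi_p$ may be supercuspidal (Corollary 5.5.1).

The construction inserts a group between $U(n-1,1)$ and $U(n,n)$. Restricted to $U(n,1)$, the Siegel Eisenstein series defines a class in $H^n$ of an $n$-dimensional ball quotient $Y$. This class dies on the divisor $X$ attached to $U(n-1,1)$, so it gives an extension of a character by $H^{n-1}(X)$.

No motivic origin for the class is known, and the main difficulty is to bound its denominators uniformly in $\mathfrak m$ and $r$. We show that the class is integral on one part of the ordinary locus. A Hecke operator then moves its failure of integrality onto a region of $Y$ with good reduction. There, $q$-de Rham cohomology shows that inertia cannot act through the highly ramified characters that act on the Eisenstein class.

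#### 1.1.1. Clarifications

The Main Theorem concerns $V_\pi$, and its Euler factors are those of $\Pi$. If the Galois representation $\rho$ attached to $\Pi$ is absolutely irreducible on every open subgroup, then $V_\pi$ is a sum of copies of $\rho$ (Proposition 2.4.1).

We take $\theta$ unramified at $\bar{\mathfrak p}$. This can be arranged by twisting both $\pi$ and $\theta$, since $\pi_p$ is arbitrary.

#### 1.1.2. What is not proved here

The factor $\mathcal E(\eta)$ vanishes when $\eta$ is at most tamely ramified at $\mathfrak p$. In particular, the reciprocity law gives no information at conjugate self-dual twists. We do not treat the cyclotomic variable, other signatures, or CM fields of higher degree, and we do not optimize powers of $p$.

### 1.2. History

For $n=1$ the corresponding classes are elliptic units [Kat93]. For $n=2$, Euler systems over $\mathcal K$ were obtained from Beilinson–Flach elements [LLZ, KLZ]. For $n=3$ there is the Euler system of Loeffler, Skinner and Zerbes [LSZ], built from Siegel units. In arbitrary rank, the Euler systems of Graham–Shah [GS] and Lai–Skinner [LS] are anticyclotomic: they live over ring class fields.

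The closest result is that of Burungale and Sangiovanni Vincentelli [BSV]. Using theta classes on modular curves, they construct an Euler system along $\mathcal K(\mathfrak p^\infty)$ for elliptic newforms of arbitrary type at $p$, with a reciprocity law of the shape above. They also reach the characters excluded in §1.1.2, so for $n=2$ their theorem is stronger than ours.

Extensions built from Eisenstein cohomology go back to Harder [Har]. The idea of obtaining Euler systems from Eisenstein series in relative cohomology, with integrality supplied by $p$-adic Hodge theory, is due to Sharifi–Wake, Skinner and Sangiovanni Vincentelli; see [Sha]. The introduction to the first part of [BSV] announces work in progress by Sangiovanni Vincentelli and Skinner on unitary Shimura varieties. We have not seen that work.

We borrow several further ideas:

- Separating an Eisenstein class from the rest of ordinary cohomology by the action of inertia is modelled on Ohta [Oht].
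- The dynamics of the Hecke operator are those of [BP].
- Section 4.3 adapts arguments about Wach modules [Wac] and decompletion [BR].
- Proving a reciprocity law modulo $p^r$ at level $p^r$ is Kato's method [Kat93, Kat04].

### 1.3. Contents and structure

Section 2 sets up the geometry. Section 3 defines the Eisenstein series and computes the zeta integrals. Section 4 bounds the denominators. Section 5 constructs the Euler system, proves the reciprocity law, and states the Main Theorem.

### 1.4. Notation and conventions

Fix $\mathcal K\subset\mathbb C\cong\mathbb C_p$, and let $\mathfrak p$ be the resulting prime. Put $\breve{\mathbb Z}_p=W(\bar{\mathbb F}_p)$. Let $I$ be the inertia group at $\mathfrak p$ and $\chi$ the cyclotomic character. Fix compatible primitive $p^r$-th roots of unity $\zeta_r$, and let $I_r\subset I$ be the stabilizer of $\zeta_r$. The Artin map sends uniformizers to geometric Frobenius elements, so $u\in\mathcal O_{\mathcal K,\mathfrak p}^\times=\mathbb Z_p^\times$ has $\chi(u)=u$. Put $\gamma=1+p\in\mathcal O_{\mathcal K,\mathfrak p}^\times$.

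A Hecke character $\vartheta$ has *weight* $w$ if $\vartheta_\infty(z)=z^{-w}$ and it is unramified at $\bar{\mathfrak p}$. Its $p$-adic avatar is $\hat\vartheta(x)=\vartheta(x_f)x_{\mathfrak p}^{-w}$. The units of $\mathcal K$ inject into $\mathbb F_p^\times$, so we may fix a character $\psi$ of weight $1$ and conductor dividing $\mathfrak p$.

Let $\mathcal G_{\mathfrak m,r}$ be the ray class group modulo $\mathfrak m\mathfrak p^r$, and put $\mathcal G_{\mathfrak m}=\varprojlim_r\mathcal G_{\mathfrak m,r}$. Group elements are written $[\sigma]$. A superscript $\iota$ on a group ring means that $g\in G_{\mathcal K}$ acts by $[g]^{-1}$.

Cohomology of varieties is geometric. The letter $C$ denotes constants, not always the same, that are independent of $\mathfrak m$ and $r$.

## 2. Ball quotients and modular forms

### 2.1. The Shimura varieties

Let $V_0$ be a positive definite hermitian space of dimension $n-1$. Put
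$$V=V_0\oplus\mathcal Kv,\qquad W=V\oplus\mathcal Ke,\qquad\langle e,e\rangle=-\langle v,v\rangle>0.$$
A superscript $-$ negates the form. We identify $V^-$ with $V_0^-\oplus\mathcal Ke$ by $v\mapsto e$. The doubled space is then
$$\mathbb W=V\oplus V^-=W\oplus V_0^-.$$
At a split prime $\ell=\mathfrak l\bar{\mathfrak l}$ we have $U(W)(\mathbb Q_\ell)=GL(W_{\mathfrak l})$. Fix lattices $\Lambda_V=\Lambda_0\oplus\mathbb Z_pv\subset V_{\mathfrak p}$ and $\Lambda=\Lambda_V\oplus\mathbb Z_pe$.

Let $X_0$ and $Y_0$ be the Shimura varieties over $\mathcal K$ of $U(V)$ and $U(W)$, with neat tame level and with level at $p$ given by these lattices. We normalize them as follows; see [RSZ]. Fix an elliptic curve $A_0/\breve{\mathbb Z}_p$ with complex multiplication and $A_0[\mathfrak p^\infty]=\mu_{p^\infty}$. Over $\breve{\mathbb Z}_p$, the variety $Y_0$ classifies polarized abelian schemes $\mathcal A$ of signature $(n,1)$, with level structure on $\mathrm{Hom}_{\mathcal K}(H_1(A_0),H_1(\mathcal A))$.

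The $p$-divisible group $G=\mathcal A[\mathfrak p^\infty]$ has dimension $n$ and height $n+1$. Put $\omega=\omega_{G^\vee}$. The map $X_0\to Y_0$ is $\mathcal A\mapsto\mathcal A\times A_0$. The map from $Y_0$ to the Shimura variety of $\mathbb W$ is $\mathcal A\mapsto\mathcal A\times B$, for a fixed $B$ of signature $(0,n-1)$.

A bar denotes the toroidal compactification, which is canonical here [Lan13]. On it we use the Kummer étale topology and logarithmic differentials. The Kodaira–Spencer map gives $\Omega^1=\omega\otimes\omega_G$.

### 2.2. Coefficients and the Hodge–Tate projection

Let $\mathbb L$ be the local system attached to $\Lambda$. Over $\breve{\mathbb Q}_p$ it equals $T_pG(-1)$. For integers $k\ge n$ and $d\ge0$, put
$$\mathbb V=\det\mathbb L\otimes\mathrm{Sym}^{k-n}\mathbb L\otimes(\mathbb L^\vee)^{\otimes d},\qquad\mathcal V=\omega^{k-n+1}\otimes(\det\omega_G)^{-1}\otimes\omega_G^{\otimes d}.$$
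The system $\mathbb V$ is pure of weight $0$. We use the same notation for $U(V)$. The decomposition $\Lambda=\Lambda_V\oplus\mathbb Z_pe$ gives a restriction map on coefficients.

For a Shimura variety $Y$ of $U(W)$ of any level, put $M_w(Y)=H^0(\bar Y_{\mathbb C_p},\omega^w\otimes\omega_G^{\otimes d})$. Define $M_w(X)$ likewise for $U(V)$.

The Hodge–Tate map $\mathbb L\otimes\hat{\mathcal O}\to\omega\otimes\hat{\mathcal O}(-1)$ has kernel $\mathrm{Lie}\,G\otimes\hat{\mathcal O}$. It induces a filtration on $\mathbb V\otimes\hat{\mathcal O}$ with quotient $\mathcal V\otimes\hat{\mathcal O}(n-k-1)$, whose other graded pieces have larger Tate twist. The primitive comparison theorem [Sch, DLLZ] therefore gives maps
$$\mathrm{HT}:H^n(Y,\mathbb V)\otimes\mathbb C_p\to M_{k+1}(Y)(-k-1),\qquad\mathrm{HT}:H^{n-1}(X,\mathbb V)\otimes\mathbb C_p\to M_k(X)(-k).$$
No other term of the Hodge–Tate spectral sequence has the indicated twist. So each map is the projection onto that summand of the Hodge–Tate decomposition.

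### 2.3. Level structures at $p$

Put $\xi=v+e$. For $r\ge1$, let $Y_r$ and $X_r$ have as level at $p$ the stabilizers of $\xi$ and of $v$ modulo $p^r$. The inclusion $U(V)\subset U(W)$ gives $\iota_r:X_r\to Y_r$. Multiplying $\xi$ by $u\in\mathbb Z_p^\times$ defines the diamond operator $\langle u\rangle$.

Over $\mathbb C_p$, the variety $Y_r$ classifies points $P=\xi\otimes\zeta_r\in G[p^r]$ of order $p^r$. This moduli problem gives a second model over $\breve{\mathbb Q}_p$, which we call the *$P$-model*. In it, $g\in I$ acts on cohomology by $\langle\chi(g)\rangle^{-1}g$.

The Hecke operator $U$ sends $(G,P)$ to the sum of the $p^n$ pairs $(G/\langle p^{r-1}P\rangle,P')$ with $pP'=P$. Let $t$ act by $p$ on $\xi$ and trivially on $\Lambda_V$. On cohomology with coefficients in $\mathbb V$ we normalize
$$U=p^{k+1-n}\sum_{x\in\Lambda_V/p}n_xt^{-1},\qquad n_x\xi=\xi+p^rx,\quad n_x|_{\Lambda_V}=1.\tag{2.1}$$
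This preserves the integral structure and commutes with the traces from level $r+1$ to level $r$. We write $e_U$ for the ordinary projector.

Two regions of $\bar Y_r$ will matter.

**The region $Y^{\text{ét}}$.** Let $\mathfrak Y^{\text{ét}}$ classify ordinary points together with a $P$ that generates $G^{\text{ét}}[p^r]$. The map $G\mapsto G/\langle P\rangle$ identifies it with an Igusa variety [Lan18]. So it is a smooth formal scheme over $\breve{\mathbb Z}_p$, with generic fibre in the $P$-model.

If $q_1,\dots,q_n$ are Serre–Tate coordinates on $Y_0$, then $u_i=q_i^{1/p^r}$ are coordinates on $\mathfrak Y^{\text{ét}}$. Hence
$$\Omega^n_{\mathfrak Y^{\text{ét}}}\otimes\mathcal V=p^{-rn}\,\omega^{k+1}\otimes\omega_G^{\otimes d}.\tag{2.2}$$
On this region $U$ is the trace along the Frobenius lift $u_i\mapsto u_i^p$. Define $\mathfrak X_r^{\text{ét}}$ in the same way. Its generic fibre is the inverse image of that of $\mathfrak X_1^{\text{ét}}$, meets every geometric component, and is mapped by $\iota_r$ into that of $\mathfrak Y^{\text{ét}}$.

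**The region $Y^\mu$.** Let $\mathfrak Y^\mu$ classify embeddings $\xi:\mu_{p^r}\to G$. By rigidity of groups of multiplicative type, it is étale over the smooth formal model of $\bar Y_0$. So it is smooth over $\breve{\mathbb Z}_p$, with generic fibre in the canonical model.

We write $Y^{\text{ét}}$ and $Y^\mu$ for the closures of the generic fibres in the adic space of $\bar Y_r$.

**Lemma 2.3.1.** *The set $Y^{\text{ét}}$ has a basis of open neighbourhoods $R_0$ stable under $I$ and $U$. Let $R_m$ be the set of points all of whose $U^m$-images lie in $R_0$. If $R_0$ is small, the $R_m$ increase to the complement of $Y^\mu$.*

*Proof.* At a rank one point with trivialized Tate module, the Hodge–Tate map gives a linear form $h$ on $\Lambda$, up to a scalar. It varies continuously, also along the boundary [BP, §4.4]. Its kernel in $\Lambda$ corresponds to the multiplicative part of $G$. Thus:

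- $Y^{\text{ét}}$ is the locus where $h/h(\xi)$ takes values in $\mathbb Z_p$;
- $Y^\mu$ is the locus where $h(\xi')=0$ for some $\xi'\in\xi+p^r\Lambda_V$.

In the coordinates $(h(\xi):h|_{\Lambda_V})$, the $U^m$-images of $h$ are $(p^{-m}h(\xi'):h|_{\Lambda_V})$, for $\xi'$ as above. They tend to $(1:0)$, uniformly on compact subsets of the complement of $Y^\mu$. A point of $Y^\mu$ always has an image in $Y^\mu$. Take for $R_0$ the locus where $h/h(\xi)$ is within a small distance of $\mathrm{Hom}(\Lambda,\mathbb Z_p)$. ∎

### 2.4. The Galois representation attached to $\pi$

Let $\kappa$ be a partition of $d$ with at most $n-1$ parts, and let $S_\kappa$ be its Schur functor. Let $\pi$ be an irreducible cuspidal representation of $U(V)$ generated by a holomorphic section $\varphi$ of $\omega^k\otimes S_\kappa\omega_G$. Every holomorphic discrete series has such a weight after a twist by a power of the determinant.

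We assume that the base change $\Pi$ is cuspidal. Then $\pi_p$ is generic, so by newvector theory we may take $\varphi$ on $X:=X_b$, for some $b\ge1$. By weak approximation we may translate $\varphi$ away from $p$ so that $\varphi(1)\ne0$.

Fix $\theta$ of weight $k$ with $\theta(\gamma)=1$. Let $S\not\ni p$ be a finite set of primes such that all the data are unramified outside $Sp$. We include in $S$ an auxiliary split prime $\ell_0=\mathfrak l_0\bar{\mathfrak l}_0$ at which the data are also unramified.

Let $L\subset\mathbb C_p$ be a large finite extension of $\mathbb Q_p$, and put $\mathcal O=\mathcal O_L\otimes_{\mathbb Z_p}\breve{\mathbb Z}_p$. Statements about modular forms with coefficients in $\mathcal O$ are meant for every embedding of $L$. Since $p$ splits, conjugating $\hat\theta$ by such an embedding does not change its weight.

Write $\langle\ ,\varphi\rangle$ for the Petersson product. Define $V_\pi$ to be the quotient of $H^{n-1}(X,\mathbb V)\otimes L$ by the largest $G_{\mathcal K}$-stable subspace killed by $\langle\mathrm{HT}(\ ),\varphi\rangle$. Let $\rho$ be the Galois representation attached to $\Pi|\cdot|^{(1-n)/2}$ [CH].

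**Proposition 2.4.1.** *The representation $V_\pi$ is non-zero and pure of weight $n-1$. The summand $\mathbb C_p(-k)$ occurs at $\mathfrak p$ in each of its non-zero subrepresentations. If $\rho$ is absolutely irreducible on every open subgroup, then $V_\pi$ is a sum of copies of $\rho$.*

*Proof.* Non-vanishing and the second assertion follow from the definition. The spherical Hecke algebra acts on $V_\pi$ through $\pi$. Eigensystems in boundary cohomology have non-cuspidal base change, by [Lab] applied to $U(V_0)$. So $V_\pi$ is a subquotient of interior cohomology, and is pure.

The last assertion is proved by Nekovář's method [Nek]. Let $\mathbf G$ be the Zariski closure of $G_{\mathcal K}$ acting on $\rho\oplus V_\pi$. By the congruence relation [Wed], each $g\in\mathbf G$ satisfies on $V_\pi$ the characteristic polynomial of $\rho(g)$. So the weights of $V_\pi$ are among those of $\rho$, and the kernel of $\rho$ on $\mathbf G$ is the unipotent radical $\mathbf N$.

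The Hodge–Tate cocharacter $\nu$ has distinct weights on $\rho$. If $x\in\mathbf N$ commutes with $\nu$, then $x\nu(z)$ satisfies a separable polynomial for generic $z$, so $x=1$. Thus $\mathrm{Lie}\,\mathbf N$ has no zero weight. Its weights are differences of weights of $\rho$, so they lie in the root lattice. A non-zero representation with weights in the root lattice has a zero weight. Hence $\mathbf N=1$, and $V_\pi$ is semisimple.

Each constituent contains the extreme $\nu$-weight of $\rho$. It is therefore $\rho\otimes\tau$, with $\tau$ a representation of $\pi_0(\mathbf G)$. In any component of $\mathbf G$, choose $g$ whose diagonal entry on that extreme weight line is non-zero. As $z$ tends to $0$ or $\infty$, the element $\rho(g\nu(z))$ has a unique largest eigenvalue. The polynomial identity then forces $\tau(g)=1$. ∎

## 3. Eisenstein series and zeta integrals

**Plan of this section.** We choose Siegel sections, show that they give an Eisenstein measure, and compute the zeta integrals. The method is that of [EHLS], with different local data. We work to the left of the centre, and the section at $p$ does not involve an ordinary vector of $\pi$.

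Throughout, $\mathfrak m$ is prime to $Sp$, $r\ge b$, and $\eta$ is a character of $\mathcal G_{\mathfrak m,r}$. We let $\vartheta$ be $\theta\eta$ or $\theta\psi\eta$, of weight $w=k$ or $k+1$ respectively.

### 3.1. The local sections

Let $\mathcal L\subset V\oplus V^-$ be the diagonal, with stabilizer $Q$. A Siegel section is a function on $U(\mathbb W)(\mathbb A)$ satisfying
$$f(xg)=\vartheta(\det x|_{\mathcal L})\,|\det x|_{\mathcal L}|^n\,f(g),\qquad x\in Q(\mathbb A).$$
Equivalently, it is a homogeneous function of the based Lagrangian $g^{-1}\mathcal L$. We replace $\vartheta$ by $\vartheta|\cdot|^s$ to define Eisenstein series, and continue them to $s=0$.

Let $\ell=\mathfrak l\bar{\mathfrak l}$ be split. A Lagrangian whose $\mathfrak l$-part is transversal to $V_{\mathfrak l}$ is the graph of a matrix $g\in\mathrm{Hom}(V^-_{\mathfrak l},V_{\mathfrak l})=M_n(\mathbb Q_\ell)$. Its two parts have bases projecting to the standard bases of $V^-_{\mathfrak l}$ and $V_{\bar{\mathfrak l}}$. For a Schwartz function $\Phi$, let $f_\Phi$ take the value $\Phi(g)$ on this based Lagrangian and vanish off the big cell. For $h\in U(V)(\mathbb Q_\ell)$ we then have
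$$f_\Phi(h,1)=\vartheta_{\bar{\mathfrak l}}(\det g)\,|\det g|^n\,\Phi(g),\qquad g=h_{\mathfrak l}^{-1}.\tag{3.1}$$

We choose the following sections.

- **At $\infty$:** $J^{-w}|J|^{-2(n-w+s)}$, where $J$ is the automorphy factor of $\det\omega_{G^\vee}$ on $U(\mathbb W)$, with $J(1)=1$.
- **At $p$:** $f_{\Phi_r}$ for $\mathfrak l=\mathfrak p$, where $\Phi_r$ is the characteristic function of $\{g\in M_n(\mathbb Z_p):gv\equiv v\bmod p^r\}$.
- **At $\ell_0$:** $f_\Phi$ for $\mathfrak l=\bar{\mathfrak l}_0$, where $\hat\Phi$ is the characteristic function of $GL_n(\mathbb Z_{\ell_0})$.
- **At the other $\ell\in S$, and at those $\ell$ all of whose prime factors divide $\mathfrak m$:** the section supported on $Q\cdot(K_\ell\times1)$ and equal to $1$ on $K_\ell\times1$. Here $K_\ell$ is the level of $X$ at $\ell$.
- **If $\mathfrak l\mid\mathfrak m$ and $\bar{\mathfrak l}\nmid\mathfrak m$:** $f_\Phi$, where $\Phi$ is the characteristic function of $M_n(\mathbb Z_\ell)$.
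- **Elsewhere:** the spherical section with value $\prod_{i=0}^{n-1}L_\ell(2n-i,\vartheta|_{\mathbb Q}\,\epsilon_{\mathcal K/\mathbb Q}^i)$ at $1$.

The tame level of $Y_r$ is taken to fix these sections and to contain that of $X$. It depends on $\mathfrak m$, whereas $X$ does not.

Applying $t$ to the bases above gives
$$t^{-1}f_{\Phi_r}=p^n\vartheta_{\mathfrak p}(p)^{-1}f_{\Phi_{r+1}}\quad(r\ge0),\qquad\sum_xn_xf_{\Phi_{r+1}}=f_{\Phi_r}.\tag{3.2}$$
Moreover, an element of $GL(\Lambda)$ sending $\xi$ to $u\xi$ modulo $p^r$ multiplies $f_{\Phi_r}$ by $\vartheta_{\mathfrak p}(u)$.

### 3.2. The Eisenstein measure

Along $Y_r$, the cotangent bundle of the Shimura variety of $\mathbb W$ is $(\omega\oplus\omega_B)\otimes\omega_G$. Apply the Maass–Shimura operator $d$ times to the Siegel Eisenstein series, restrict to $U(W)\times1$, and project to $(\omega_B\otimes\omega_G)^{\otimes d}$. Finally apply a fixed integral linear form on $S_\kappa\omega_B$, to be chosen in §3.3. Call the result $E_r(\vartheta)$.

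On the Igusa tower over $\mathfrak Y^{\text{ét}}$, let $x$ be a generator of $T_pG^{\text{ét}}$ lifting $P$. It determines a generator $\omega_x$ of $\omega$.

**Proposition 3.2.1.** *After multiplication by a non-zero constant independent of $\mathfrak m$, $r$ and $\eta$, the following hold.*

(i) *$E_r(\vartheta)$ belongs to $M_w(Y_r)$. It is a sum of Klingen Eisenstein series induced from $\vartheta|\cdot|^{n/2}\otimes\sigma$, for automorphic representations $\sigma$ of $U(V_0)$.*

(ii) *The operator $\langle u\rangle$ acts on it by $\vartheta_{\mathfrak p}(u)$. If $w=k+1$, then $U$ acts by the unit $\hat\vartheta(p_{\mathfrak p})^{-1}$.*

(iii) *There is a measure $d\mathrm{Eis}_r$ on $\mathcal G_{\mathfrak m}$, with values in $\mathcal O$-integral sections of $\omega_G^{\otimes d}$ on the Igusa tower, such that*
$$E_r(\theta\psi\eta)=p^{-rn}\omega_x^{k+1}\int\eta\,d\mathrm{Eis}_r,\qquad E_r(\theta\eta)=p^{-rn}\omega_x^{k}\int\hat\psi^{-1}\eta\,d\mathrm{Eis}_r.$$

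*Proof.* Let $F$ be the Siegel Eisenstein series formed with $\Phi_0$ at $p$. Expand it at the cusps whose components at $p$ and $\ell_0$ put our big cell in standard position, the other components being arbitrary. At these two primes the local Fourier coefficient of index $\beta$ is $\hat\Phi(\beta)$. The choice at $\ell_0$ therefore kills all singular $\beta$.

For non-singular $\beta$, the coefficient is a product of local Whittaker integrals.

- At unramified primes these are Laurent polynomials in values of $\vartheta$, with $p$-integral coefficients, and almost all equal $1$ [Shi97, Theorem 13.6].
- At the other primes $\ell\ne p$ they are integrals over a compact set that can be taken independent of $\vartheta$ [Kar].
- At infinity we obtain Shimura's function $\xi(y,\beta;n+s,n-w+s)$, which is holomorphic at $s=0$. Since $n-w\le0$, it vanishes there unless $\beta>0$. For $\beta>0$ it is a non-zero constant times $\det(y)^{w-n}e^{-2\pi\mathrm{tr}\,\beta y}$ [Shi82, §4].

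So $F$ is regular at $s=0$, and is there a holomorphic form of weight $w$. After normalization, each of its Fourier coefficients is a finite sum $\sum c_i\hat\vartheta(y_i)$. Here the $c_i\in\breve{\mathbb Z}_p$ and the prime-to-$p$ idèles $y_i$ are independent of $\eta$ and $w$. Our cusps meet every component of the Igusa tower of $U(\mathbb W)$. By the $q$-expansion principle [Hid, §8.4], the forms $F$ are the integrals of a measure with values in functions on that tower.

Let $Z,Z'$ be raising operators in the directions $\omega_B\otimes\omega_G$, and let $Z^-$ be a lowering operator of $U(W)$. Then $[Z^-,Z]$ is an off-diagonal element of $\mathfrak{gl}(\omega\oplus\omega_B)$. It commutes with $Z'$ and kills vectors of scalar weight. Hence $E_r(\vartheta)$ is holomorphic.

The Maass–Shimura operators agree with the integral $p$-adic differential operators at ordinary CM points [Eis, §10], and these points are dense in $Y_r$. So the derivatives of $F$ again form a measure.

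By (3.2), $E_r(\vartheta)$ is $p^{-rn}\vartheta_{\mathfrak p}(p)^r$ times the translate of this derivative by $t^{-r}$. That translate evaluates at $G/\langle P\rangle$, whose canonical differential is $p^{-r}\omega_x$. The total scalar is therefore $p^{-rn}\hat\vartheta(p_{\mathfrak p})^r$, which proves (iii).

Part (ii) follows from (2.1) and (3.2). Finally, $U(W)(\mathbb Q)$ acts transitively on the Lagrangians of $\mathbb W$, because $V_0$ is anisotropic. Unfolding over this single orbit gives the pullback formula [Shi97, §22], and hence (i). ∎

By (iii), the coefficients of $E_r$ in the group ring of $\mathcal G_{\mathfrak m,r}$ are defined over $\breve{\mathbb Q}_p$ in the $P$-model.

### 3.3. The zeta integrals

Put $E^X(\vartheta)=\mathrm{Tr}_{X_r/X}\,\iota_r^*E_r(\vartheta)$. The trace replaces $\Phi_r$ by $\Phi_b$, so this form is independent of $r$.

**Proposition 3.3.1.**

(i) *Let $\mathfrak l\nmid Sp\mathfrak m$. The series $E_r(\vartheta)$ for $\mathfrak m\mathfrak l$ is obtained from that for $\mathfrak m$ by applying a spherical Hecke operator of $U(V)(\mathbb Q_\ell)$. This operator acts on $\pi$ by $L_{\mathfrak l}(\frac{n+1}2,\Pi^\vee\otimes\vartheta)^{-1}$.*

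(ii) *There are a polynomial $\mathcal P$ in $\vartheta(\bar{\mathfrak p})$ and $\vartheta(\mathfrak l_0)$, whose coefficients are fixed Hecke operators on $X$, and a constant $\Omega\ne0$, such that*
$$\langle\mathcal PE^X(\theta\eta),\varphi\rangle=\Omega\cdot\frac{L^{Sp\mathfrak m}(\frac{n+1}2,\Pi^\vee\otimes\theta\eta)}{L_{\mathfrak l_0}(\frac{1-n}2,\Pi\otimes\theta^{-1}\eta^{-1})}.$$

*Proof.* For $\mathrm{Re}\,s\gg0$, the pairing unfolds to the integral of $f(h,1)$ against $\overline{\varphi(h)}$ over $U(V)(\mathbb A)$ [GPSR]. We compute the local factors. Abbreviate $L_{\mathfrak l}=L_{\mathfrak l}(\frac{n+1}2,\Pi^\vee\otimes\vartheta)$.

*Primes outside $Sp$.* The spherical section gives $\prod_{\mathfrak l\mid\ell}L_{\mathfrak l}$ [GPSR, Li]. If only $\mathfrak l$ divides $\mathfrak m$, then (3.1) is a Godement–Jacquet integral and gives $L_{\bar{\mathfrak l}}$. If all primes above $\ell$ divide $\mathfrak m$, we get $1$.

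These formulas hold for every spherical representation. The functions $f(h,1)$ involved are bi-invariant, so they are determined by their spherical transforms. They determine the sections, because $Q\cdot(U(V)\times1)$ is dense. This proves (i).

*Primes in $S$.* For $\ell\ne\ell_0$ we get a volume. At $\ell_0$, the Godement–Jacquet functional equation [Jac] gives a volume times
$$L_{\mathfrak l_0}\big/L_{\mathfrak l_0}(\tfrac{1-n}2,\Pi\otimes\vartheta^{-1}).$$
One factor of $\mathcal P$ is the Hecke polynomial that removes the numerator.

*The prime $p$.* Let $K_b$ be the level of $X$ at $p$. By (3.1), $f(h,1)$ is a power series in $p^{-n}\vartheta(\bar{\mathfrak p})$ with coefficients in the Hecke algebra of $K_b$. The cosets that occur correspond to the lattices $\Lambda'\supset\Lambda_V$ in which $v$ is primitive.

This set of lattices is closed under passage to intermediate lattices. By Möbius inversion, the power series has a polynomial inverse, supported on the $\Lambda'$ with $p\Lambda'\subset\Lambda_V$. This inverse is the other factor of $\mathcal P$. With it, the local integral becomes a volume.

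*The archimedean place.* The Lagrangian $g^{-1}\mathcal L$ is the graph of a unitary matrix. Let $u(g)$ be its block between $V_0$ and $V_0^-$, so that $u(1)=1$ and $\|u\|\le1$. A raising operator $Z$ in this block fixes $\bar J$ and satisfies $J(g\exp Z)=J(g)\det(1-Zu(g))$. Hence
$$f(g\exp Z)=f(g)\det(1-Zu(g))^{-n-s}.$$
By Cauchy's identity, the $\kappa$-component of the derivative at $s=0$ is a non-zero multiple of
$$\dim S_\kappa(\mathbb C^n)\cdot|J|^{2(k-n)}\cdot J^{-k}S_\kappa(u).$$

On $U(V)(\mathbb R)$, the function $J^{-k}S_\kappa(u)$ is holomorphic, being a normal derivative of $J^{-k}$. It is equivariant on both sides under the maximal compact subgroup and equals $1$ at the identity. So it is the matrix coefficient of the lowest $K$-type of $\pi_\infty$.

The zeta integral is therefore a non-zero multiple of $\int|J|^{-2n}\|S_\kappa(u)\|^2dh$. On the ball, $|J|^{-2n}dh$ is Lebesgue measure. The integral thus converges for $\mathrm{Re}\,s>-1$ and is positive at $s=0$.

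What remains is the value of our linear form on $\overline{\varphi(1)}$. We choose the form so that this value is non-zero. ∎

## 4. Integrality of étale Eisenstein classes

**Plan of this section.** We attach an étale class to $E_r(\theta\psi\eta)$, study cohomology on $Y^{\text{ét}}$ and with support on $Y^\mu$, and combine the two results in Theorem 4.4.1.

### 4.1. The classes

**Proposition 4.1.1.** *Let $\vartheta=\theta\psi\eta$ with $\eta(\gamma)\ne1$. Let $\mathcal H\subset H^n(Y_r,\mathbb V)\otimes\bar{\mathbb Q}_p$ be the sum of the generalized eigenspaces for the Hecke eigensystems of Proposition 3.2.1(i). Then $G_{\mathcal K}$ acts on $\mathcal H$ by $\hat\vartheta$.*

*Proof.* Put $\nu=\vartheta|\cdot|^{n/2}$; this character is not unitary. At a split prime, the Satake parameters are $\nu(\mathfrak l)$, $\nu(\bar{\mathfrak l})^{-1}$, and those of $\sigma$.

The parameters of a unitary representation, such as $\sigma$, are stable under $z\mapsto1/\bar z$. The first two parameters are stable only if $\vartheta(\ell)>0$. This fails for many split $\ell$, because $\vartheta|_{\mathbb Q}$ is ramified at $p$. So our eigensystems do not occur in interior cohomology, and $\mathcal H$ injects into boundary cohomology.

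Boundary cohomology is a sum of representations induced from pairs $\nu'\otimes\sigma'$. By Pink's theorem [Pin], Galois acts on such a summand through the reciprocity law on the cusps. The isotropic line at a cusp is $\mathrm{Hom}_{\mathcal K}(H_1(A_0),\mathcal K(1))$. So arithmetic Frobenius at $\mathfrak l$ translates the cusps by the inverse of a uniformizer at $\bar{\mathfrak l}$. The Galois character of the summand is therefore the avatar of $(\nu'^c)^{-1}|\cdot|^{-n/2}$, where $c$ is complex conjugation.

Compare the non-symmetric parts of the Satake parameters at the primes where $\vartheta(\ell)$ is not positive. These primes generate every ray class group, so $\nu'$ is $\nu$ or $(\nu^c)^{-1}$. The first case gives Frobenius weight $2n-k-1<n$, which cannot occur in $H^n$ of a smooth variety. The second gives $\hat\vartheta$. ∎

It follows that $\mathrm{HT}$ is injective on $\mathcal H\otimes\mathbb C_p$ and that its image contains $E_r(\vartheta)$. Let $c_{\mathfrak m,r}$ be the element with coefficients in the group ring whose $\eta$-component is the class in $\mathcal H\otimes\mathbb C_p$ satisfying
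$$\mathrm{HT}(c_{\mathfrak m,r}(\eta))=(\eta(\gamma)-1)E_r(\theta\psi\eta).$$
The component is $0$ when $\eta(\gamma)=1$.

In the $P$-model, $I$ acts on these classes by $\chi^{-k-1}$, by Propositions 4.1.1 and 3.2.1(ii). It also fixes the forms. Since $\mathrm{HT}$ is equivariant and $\mathbb C_p^I=\breve{\mathbb Q}_p$, we obtain
$$c_{\mathfrak m,r}\in H^n(Y_r,\mathbb V)\otimes\mathcal O[\mathcal G_{\mathfrak m,r}][1/p].$$
An element $g\in G_{\mathcal K}$ acts on it by $\hat\theta\hat\psi(g)[g]$. The operator $U$ acts by a unit $\alpha$ of $\mathcal O[\mathcal G_{\mathfrak m,r}]$.

### 4.2. The cohomology of $Y^{\text{ét}}$

Let $R$ be the generic fibre of $\mathfrak Y^{\text{ét}}$ over $\mathbb C_p$. It has the same cohomology as its closure $Y^{\text{ét}}$ with coefficients in torsion local systems. We repeatedly use the following remark: if $U$ is locally nilpotent on the kernel of a map, then $\alpha$-eigenvectors in the image lift uniquely to $\alpha$-eigenvectors.

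**Proposition 4.2.1.**

(i) *For $i<n$, the operator $U$ is locally nilpotent on $H^i(R,\mathbb V\otimes\mathbb Q_p/\mathbb Z_p)$.*

(ii) *Let $y\in H^n(R,\mathbb V\otimes\mathbb Q_p/\mathbb Z_p)\otimes\mathcal O[\mathcal G_{\mathfrak m,r}]$ satisfy $Uy=\alpha y$. If its image with coefficients in $\mathcal V\otimes\hat{\mathcal O}/\hat{\mathcal O}^+$ vanishes locally on $\mathfrak Y^{\text{ét}}$, then $y=0$.*

*Proof.* The connected–étale sequence of $G$ gives a quotient $\mathbb V^0$ of $\mathbb V$. Up to a Tate twist it is a local system on $\mathfrak Y^{\text{ét}}$, and $\mathbb V^0\otimes\hat{\mathcal O}^+=\mathcal V\otimes\hat{\mathcal O}^+$. The coefficient map in (2.1) is invertible on $\mathbb V^0$ and topologically nilpotent on the kernel. So we may replace $\mathbb V$ by $\mathbb V^0$, which we now omit from the notation.

Call $U$ *almost nilpotent* on a module if, for each $\varepsilon>0$, each element is killed by $p^\varepsilon U^m$ for large $m$.

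Étale locally on $\mathfrak Y^{\text{ét}}$, the iterates of the Frobenius lift form a tower of Kummer $\mu_{p^m}^n$-torsors with affinoid perfectoid limit. Its integral ring modulo $p$ is a direct sum $\bigoplus B_a$ over $a\in(\mathbb Q_p/\mathbb Z_p)^n$. The $j$-th generator $\tau_j$ of the Galois group $\mathbb Z_p^n$ acts on $B_a$ by the root of unity attached to $a_j$.

By almost purity [Sch, DLLZ], the local cohomology of $\mathcal O^+/p$ is almost computed by Koszul complexes, and $U^m$ is corestriction from $p^m\mathbb Z_p^n$. In degree $i<n$, each component of this corestriction is divisible by some $(\tau_j^{p^m}-1)/(\tau_j-1)$. There are two cases.

- If $a$ has order less than $p^m$, this factor is zero on $B_a$.
- Otherwise the cohomology of $B_a$ is killed by $\zeta_m-1$.

By the Leray spectral sequence, $U$ is almost nilpotent on $H^i(R,\mathcal F)$ for $i<n$, and on the locally trivial classes in $H^n(R,\mathcal F)$. Here $\mathcal F$ is any filtered union of iterated extensions of $\mathcal O^+/p$, for example $\hat{\mathcal O}/\hat{\mathcal O}^+$.

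Let $\varpi=p^\flat$, and put
$$\mathcal Q=\varinjlim_{\varepsilon\to0}\hat{\mathcal O}^\flat/\varpi^\varepsilon\hat{\mathcal O}^{\flat+}.$$
On bounded subsheaves, the transition maps factor through maps isomorphic to multiplication by a small power of $\varpi$. So almost zero classes die in the cohomology of $\mathcal Q$, and $U$ is locally nilpotent on $H^i(R,\mathcal Q)$ for $i<n$.

Frobenius minus $1$ is bijective on topologically nilpotent sections. We therefore have an exact sequence
$$0\to\mathbb F_p\to\mathcal Q\to\mathcal Q\to0.$$
This proves (i) modulo $p$, and (i) follows by dévissage.

For (ii), the image of $y$ in $H^n(R,\hat{\mathcal O}/\hat{\mathcal O}^+)$ is a locally trivial eigenvector, hence almost zero. Suppose $y\ne0$. A multiple of $y$ of order $p$ lifts, by (i), to a non-zero eigenvector $y_1$ with coefficients modulo $p$. Its image in $H^n(R,\mathcal O^+/p)$ is almost zero, because $U$ is almost nilpotent on $H^{n-1}(R,\hat{\mathcal O}/\hat{\mathcal O}^+)$. So $y_1$ dies in $H^n(R,\mathcal Q)$.

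Frobenius-fixed vectors that are independent over $\mathbb F_p$ remain independent over $\bar{\mathbb F}_p$. Hence $y_1$ lies in the span of the image of $H^{n-1}(R,\mathcal Q)$. But $U$ is locally nilpotent there, a contradiction. ∎

### 4.3. Classes supported on a region of good reduction

Let $\bar Z$ be a proper variety of dimension $m$ over $\breve{\mathbb Q}_p$, and $j:Z\to\bar Z$ a smooth dense open subvariety. Let $\mathfrak A$ be a quasi-compact smooth formal scheme over $\breve{\mathbb Z}_p$ whose generic fibre $A^\circ$ is open in $\bar Z$. Assume that the boundary extends to a relative simple normal crossings divisor on $\mathfrak A$. Let $A$ be the closure of $A^\circ$.

Let $\mathcal J$ be a finite free $\breve{\mathbb Z}_p/p^N$-module on which $I$ acts linearly through a finite quotient of $\chi(I)$.

**Proposition 4.3.1.** *Let $A_0\supset A_1\supset\cdots$ be $I$-stable closed neighbourhoods of $A$ with intersection $A$. Suppose that $y\in H^a(Z,\mathcal J)$ has compatible $I$-invariant lifts to the groups $H^a_{A_i}(\bar Z,Rj_*\mathcal J)$. Then for every $y'\in H_c^{2m-a}(Z,\mathbb Z_p)$, the element $\langle y,y'\rangle\in\mathcal J(-m)$ is killed by*
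$$\prod_{i=0}^h([\gamma]-\gamma^{-i}).$$
*Here $[\gamma]$ denotes the action of $\gamma$, and $h$ depends only on $m$.*

*Proof.* We absorb the twist $(-m)$ into $\mathcal J$. Let $q\in A_{\inf}$ be the Teichmüller lift of $(\zeta_r)_r$. Put $\mu=q-1$ and $A^+=\breve{\mathbb Z}_p[[\mu]]$. Tensor products with $\mathcal J$ are over $\breve{\mathbb Z}_p$.

*Step 1: a functional.* Put $\mathcal F=j_!\mathbb A_{\inf}/(p^N,\mu^M)$. This sheaf comes from the étale site. Its cohomology on $A$ is the colimit of its cohomology on the $A_i$, and is almost isomorphic to its cohomology on $A^\circ$.

Take the cup product with the lifts of $y$, and then apply the trace, using primitive comparison on $\bar Z$. Letting $M\to\infty$ gives an $A_{\inf}$-linear, $I$-equivariant map
$$\lambda:H^{2m-a}(A^\circ,j_!\mathbb A_{\inf}/p^N)\to\mathcal J\otimes A_{\inf},\qquad\lambda(y')=\langle y,y'\rangle.$$
This is an honest map, because $A_{\inf}/p^N$ equals its module of almost elements.

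*Step 2: $q$-de Rham cohomology.* For a smooth formal scheme over $\breve{\mathbb Z}_p$, the $q$-de Rham complex $q\Omega$ is a functorial complex of $A^+$-modules with an action of $\mathbb Z_p^\times$. It has the following properties.

- Modulo $\mu$ it computes de Rham cohomology, with trivial action [BS, §16].
- Its completed base change to $A_{\inf}$ is $A\Omega$ [BS, §17].
- The complex $A\Omega$ is the cohomology of $L\eta_\mu R\nu_*\mathbb A_{\inf}$, where $\nu$ is the projection from the generic fibre. So its map to $\mathbb A_{\inf}$-cohomology has cone killed by a power of $\mu$ depending only on the dimension [BMS, §§6, 9].

Form the total complex of $q\Omega/p^N$ over $\mathfrak A$ and its boundary strata. Let $\mathcal N\subset\mathcal J\otimes A_{\inf}$ be the image under $\lambda$ of its cohomology in degree $2m-a$. Then $\mathcal N$ is an $A^+$-module fixed by $\ker\chi$, and
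$$(g-1)\mathcal N\subset\mu\mathcal N\qquad(g\in\mathbb Z_p^\times).$$
Since $g\mu\equiv\chi(g)\mu\bmod\mu^2$, it follows that
$$\prod_{i=0}^{l-1}(g-\chi(g)^i)\,\mathcal N\subset\mu^l\mathcal N\qquad(l\ge1).\tag{4.1}$$

*Step 3: $\mathcal N\subset\mathcal J\otimes A^+$.* The invariants of $\ker\chi$ in $A_{\inf}/p^N$ form the completed direct sum of the modules $q^\beta A^+/p^N$, for $\beta\in\mathbb Z[1/p]\cap[0,1)$. Suppose that $\mathcal N$ has non-zero image modulo $\mathcal J\otimes A^+$. Take an element $z$ of order $p$ in that image.

Apply (4.1) with $g$ a topological generator and $l=(p-1)p^M$. Modulo $p$ the product equals $g^l-1$. So $(g^l-1)z$ is divisible by $\mu^{(p-1)p^M}$.

Let $q^\beta f$ be a non-zero component of $z$, where $\beta$ has denominator $p^i>1$. For large $M$, the element $g^l$ acts trivially on $\mathcal J$ and preserves the summand of index $\beta$. We have
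$$(g^l-1)(q^\beta f)=q^\beta\big((q^{\beta(\chi(g)^l-1)}-1)g^lf+(g^l-1)f\big).$$
The first term has $\mu$-adic order exactly $\mathrm{ord}f+p^{M+1-i}$. The second has order at least $\mathrm{ord}f+p^{M+1}-1$, which is larger. Hence $\mathrm{ord}f+p^M\ge(p-1)p^M$ for all large $M$. This is impossible, since $p>2$.

*Step 4: conclusion.* The module $A_{\inf}/p^N$ has a topological basis $(a_i)$ over $A^+/p^N$ with $a_0=1$. By Step 2, for some $h=h(m)$ we can write
$$\mu^h\langle y,y'\rangle=\sum a_in_i,\qquad n_i\in\mathcal N,\quad n_i\to0.$$
By Step 3 we may compare coefficients, and so $\mu^h\langle y,y'\rangle=n_0\in\mathcal N$. Apply (4.1) with $g=\gamma$ and $l=h+1$, and take the coefficient of $\mu^h$. This gives
$$\prod_{i=0}^h(\gamma^h[\gamma]-\gamma^i)\langle y,y'\rangle=0.\qquad∎$$

### 4.4. The bound on denominators

**Theorem 4.4.1.** *There are $C$ and $h$, independent of $\mathfrak m$ and $r$, such that, with*
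$$\Delta_0=p^C\prod_{|i|\le h}([\gamma]-\gamma^i),$$
*the class $\Delta_0c_{\mathfrak m,r}$ lies in the image of $H^n(Y_r,\mathbb V)\otimes\mathcal O[\mathcal G_{\mathfrak m,r}]$.*

*Proof.* By (2.2) and Proposition 3.2.1(iii), $\mathrm{HT}(c_{\mathfrak m,r})$ is an integral section of $\Omega^n\otimes\mathcal V$ on $\mathfrak Y^{\text{ét}}$. On a small affine open, $H^n(\hat{\mathcal O}^+)$ and $\Omega^n\hat\otimes\mathcal O_{\mathbb C_p}(-n)$ agree up to $p^C$-torsion [BMS, §8; DLLZ].

Let $y$ be the image of $p^Cc_{\mathfrak m,r}$ with coefficients in $\mathbb V\otimes\mathbb Q_p/\mathbb Z_p$. It is an exact eigenvector for $U$ and for Galois. By Proposition 4.2.1(ii), it vanishes on $Y^{\text{ét}}$. By Proposition 4.2.1(i), it has a unique $\alpha$-eigenlift to cohomology relative to $Y^{\text{ét}}$. By uniqueness, this lift is $I$-invariant once we give the coefficients the action of $\mathcal O[\mathcal G_{\mathfrak m,r}]^\iota\otimes(\hat\theta\hat\psi)^{-1}$.

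Relative cohomology is a filtered colimit, over neighbourhoods $R_0$ as in Lemma 2.3.1 and over coefficients modulo $p^N$. So the lift comes from an invariant $\alpha$-eigenclass $y_0$ relative to some $R_0$, modulo some $p^N$. Let $A_i$ be the complement of $R_i$. The classes $\alpha^{-i}U^iy_0$ are compatible and invariant, and have support in $A_i$. By Lemma 2.3.1, $\bigcap A_i=Y^\mu$.

Let $f:Z\to Y_r$ be the $(k+1+d)$-th fibre power of $\mathcal A$. Up to a shift, a Tate twist and a bounded power of $p$, the sheaf $\mathbb V$ is a direct summand of $Rf_*\mathbb Z_p$. Over $Y_0$, this fibre power has a smooth compactification over $\breve{\mathbb Z}_p$, with simple normal crossings boundary, mapping to $\bar Y_0$ [Lan12]. Let $\bar Z$ and $\mathfrak A$ be its pullbacks to $\bar Y_r$ and $\mathfrak Y^\mu$. Then $\mathfrak A$ is smooth, and Proposition 4.3.1 applies.

On our coefficients, $\gamma\in I$ acts as multiplication by $\gamma^{k+1}[\gamma]^{-1}$. So for suitable $C$ and $h$, the class $\Delta_0c_{\mathfrak m,r}$ pairs integrally with $H^n_c(Y_r,\mathbb V^\vee)$. Poincaré duality completes the proof. ∎

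## 5. Construction of the Euler system

### 5.1. Extension classes

The cohomology of $Y_r$ may have unbounded torsion, and Theorem 4.4.1 gives a Galois eigenvector only modulo torsion. The following lemma deals with this. Tensor products of complexes are derived.

**Lemma 5.1.1.** *Let $\Psi:\mathcal C\to\mathcal D$ be a map of complexes of $\mathbb Z_p$-modules with an action of a group $\Gamma$. Let $\mathbf T$ be a torsion-free, $p$-adically separated $\Gamma$-module, and let $\mathrm{pr}:H^{n-1}(\mathcal D)[1/p]\to\mathbf T[1/p]$ be equivariant.*

*Assume that $\mathrm{pr}(y)\in\mathbf T$ whenever the image of $y$ in $H^{n-1}(\mathcal D\otimes\mathbb Q_p/\mathbb Z_p)$ comes from $H^{n-1}(\mathcal C\otimes\mathbb Q_p/\mathbb Z_p)$.*

*Then every $c\in H^n(\mathcal C)$ that is invariant modulo torsion and satisfies $\Psi(c)=0$ determines a class $\delta(c)\in H^1(\Gamma,\mathbf T)$. This class depends only on $c$ modulo torsion, and is linear and functorial.*

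*Proof.* The assumption implies that $\mathrm{pr}$ kills the image of $H^{n-1}(\mathcal C)[1/p]$. Lift $c$ to $\tilde c$ in $H^n$ of the mapping fibre of $\Psi$. After inverting $p$, the element $(g-1)\tilde c$ comes from some $y_g\in H^{n-1}(\mathcal D)[1/p]$. Since $(g-1)\tilde c$ is integral, the long exact sequence with coefficients in $\mathbb Q_p/\mathbb Z_p$ shows that $\mathrm{pr}(y_g)\in\mathbf T$. This is the required cocycle. The same argument shows that other choices change it by a coboundary. ∎

### 5.2. The classes and their norm relations

Let $\mathbf H$ be the quotient of $H^{n-1}(X,\mathbb V)[1/p]$ by the largest $G_{\mathcal K}$-stable subspace killed by $\mathrm{HT}$.

Consider the largest $G_{\mathcal K}$-stable subgroup of $H^{n-1}(X,\mathbb V\otimes\mathbb Q_p/\mathbb Z_p)$ that vanishes on the generic fibre of $\mathfrak X_b^{\text{ét}}$. Its inverse image in $H^{n-1}(X,\mathbb V)[1/p]$ is the sum of a lattice and a Galois-stable vector space. On this vector space $\mathrm{HT}$ takes values in forms with bounded denominators along $\mathfrak X_b^{\text{ét}}$, so it vanishes. The inverse image therefore maps onto a lattice $\mathbf T\subset\mathbf H$. This lattice depends only on $X$ and $\mathbb V$.

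Apply Lemma 5.1.1 to
$$\mathrm{Tr}_{X_r/X}\circ\iota_r^*:e_UR\Gamma(Y_r,\mathbb V)\to R\Gamma(X,\mathbb V),$$
tensored with $\mathcal O[\mathcal G_{\mathfrak m,r}]^\iota\otimes(\hat\theta\hat\psi)^{-1}$. Its assumption holds, because ordinary classes of degree $n-1$ vanish on $Y^{\text{ét}}$ by Proposition 4.2.1(i).

The image of $c_{\mathfrak m,r}$ in $H^n(X,\mathbb V)[1/p]$ is zero, since $\mathbb C_p(-k-1)$ does not occur there. After increasing $C$ to kill the torsion of $H^n(X,\mathbb V)$, we obtain
$$\delta_{\mathfrak m,r}=\delta(\Delta_0c_{\mathfrak m,r})\in H^1\big(\mathcal K,\mathbf T\otimes(\hat\theta\hat\psi)^{-1}\otimes\mathcal O[\mathcal G_{\mathfrak m,r}]^\iota\big).$$

Now apply $\mathcal P$, evaluated at the universal character $\hat\theta\hat\psi[\,\cdot\,]$, and project to $V_\pi$. The resulting classes $z_{\mathfrak m,r}$ have coefficients in a fixed lattice.

After inverting $p$, the $\eta$-component of $z_{\mathfrak m,r}$ is linear in the Eisenstein series. By functoriality, the construction is compatible with traces and with the action of $U(V)(\mathbb A_f^p)$. Two relations follow.

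- The trace from $X_{r+1}$ to $X_r$ turns $\Phi_{r+1}$ into $\Phi_r$. So $z_{\mathfrak m,r+1}$ maps to $z_{\mathfrak m,r}$.
- By Proposition 3.3.1(i), for $\mathfrak l\nmid\mathfrak m$,
$$z_{\mathfrak m\mathfrak l,r}(\eta)=L_{\mathfrak l}(\tfrac{n+1}2,\Pi^\vee\otimes\theta\psi\eta)^{-1}z_{\mathfrak m,r}(\eta).\tag{5.1}$$
For $\mathfrak l\mid\mathfrak m$ the sections do not change, and there is no Euler factor.

So far these relations hold modulo torsion. Let $\mathcal K_\infty$ be the union of the fields $\mathcal K(\mathfrak m\mathfrak p^r)$. A non-zero subspace of $V_\pi\otimes\hat\theta^{-1}$ fixed by $G_{\mathcal K_\infty}$ would contain a de Rham character unramified at $\bar{\mathfrak p}$. By Proposition 2.4.1, its Hodge–Tate weight at $\mathfrak p$ would also be $0$. It would then have finite order, whereas its Frobenius weight is $n-1-k\ne0$.

The torsion in our cohomology groups therefore has bounded exponent. After increasing $C$ once more, the relations hold exactly.

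Pass to the limit over $r$ and twist by $\hat\psi$, which is a character of $\mathcal G_{\mathfrak m}$. For a lattice $T\subset V_\pi\otimes\hat\theta^{-1}$ we obtain classes
$$z_{\mathfrak m}\in H^1\big(\mathcal K,T\otimes_{\mathcal O_L}\mathcal O[[\mathcal G_{\mathfrak m}]]^\iota\big).$$
Thus $z_{\mathfrak m}(\eta)$ is the value of $\varprojlim_rz_{\mathfrak m,r}$ at $\hat\psi^{-1}\eta$.

### 5.3. The explicit reciprocity law

Put $\Delta=([\gamma]-1)\Delta_0$. Fix a character $\eta$ of $\mathcal G_{\mathfrak m,r_0}$, with $r_0\ge b$, and adjoin its values to $L$. In this subsection $C$ may depend on $\eta$ and $\mathfrak m$, but not on $r$. Modulo $p^r$, the character $\hat\psi^{-1}\eta$ factors through $\mathcal G_{\mathfrak m,r}$.

**Proposition 5.3.1.** *In the cohomology of $I_{r_0}$ we have, for $r\ge r_0$,*
$$\mathrm{HT}\big(\delta_{\mathfrak m,r}(\hat\psi^{-1}\eta)\big)\equiv\pm\,\Delta(\hat\psi^{-1}\eta)\,E^X(\theta\eta)\cdot\log\chi\pmod{p^{r-C}},$$
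*up to $p^C$-torsion. The sign depends only on $n$.*

*Proof.* We may compute near the generic points of $\mathfrak X_b^{\text{ét}}$, since a form is divisible by a high power of $p$ as soon as it is so there.

For $\sigma\in\mathcal G_{\mathfrak m,r}$, let $c_\sigma$ be the coefficient of $[\sigma]$ in $\Delta_0c_{\mathfrak m,r}$. Let $\delta_\sigma\in H^1(I_r,\mathbf T(k+1)\otimes\mathcal O)$ be the corresponding coefficient of $\delta_{\mathfrak m,r}|_{I_r}$. Put
$$E'_\sigma=p^{-rn}\omega_x^{k+1}\int_\sigma d(\Delta\mathrm{Eis}_r),\qquad E_\sigma=p^{-rn}\omega_x^k\int_\sigma\hat\psi^{-1}d(\Delta\mathrm{Eis}_r).$$
Then $\mathrm{HT}(c_\sigma)=E'_\sigma$, and
$$p^{rn}E'_\sigma\equiv\hat\psi(\sigma)\,p^{rn}E_\sigma\,\omega_x\pmod{p^r}.\tag{5.2}$$

*Step 1: the local class.* We work in the $P$-model. There $\iota_r$ becomes a map
$$\mathfrak Z=\mathfrak X_r^{\text{ét}}\otimes\breve{\mathbb Z}_p[\zeta_r]\to\mathfrak Y^{\text{ét}}.$$
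Let $u_n$ be the Serre–Tate coordinate attached to $A_0[\mathfrak p^\infty]$. Locally, $\mathfrak Z$ is cut out by the condition that $u_n$ be a primitive $p^r$-th root of unity. So the map is unramified.

After shrinking, $\mathfrak Z$ is closed in an affine $\mathfrak U$ that is étale over $\mathfrak Y^{\text{ét}}$. Choose units $u,t_1,\dots,t_{n-1}$ on $\mathfrak U$ whose logarithmic differentials form a basis, with $u|_{\mathfrak Z}=\zeta_r$. Write
$$E'_\sigma=f\,d\!\log u\wedge d\!\log t_1\wedge\dots\wedge d\!\log t_{n-1},\qquad f_\sigma=(f\,d\!\log t_1\wedge\dots\wedge d\!\log t_{n-1})|_{\mathfrak Z}.$$

Let $\mathcal D$ be the cohomology complex of $\mathcal V\otimes\hat{\mathcal O}^+(n)$ on the geometric generic fibre of $\mathfrak U$. The product of Kummer classes $y=f\cdot\{u,t_1,\dots,t_{n-1}\}$ is defined over $\breve{\mathbb Q}_p$. It therefore gives an $I$-equivariant map $\mathcal O[-n]\to\mathcal D$. In $H^n(\mathcal D)$, the classes $y$ and $c_\sigma$ agree up to $p^C$-torsion, because they have the same differential form.

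Apply Lemma 5.1.1 to $p^C(c_\sigma,-1)$ and the map
$$\big(e_UR\Gamma(Y_r,\mathbb V(k+1))\otimes\mathcal O\big)\oplus\mathcal O[-n]\to\mathcal D.$$
This is allowed by Proposition 4.2.1(i). We obtain a class in $H^1(I,H^{n-1}(\mathcal D)/\text{torsion})$. Up to $p^C$-torsion, the coefficients are $(\Omega^{n-1}_{\mathfrak U}\otimes\mathcal V)\hat\otimes_{\breve{\mathbb Z}_p}\mathcal O_{\mathbb C_p}(1)$. Since $\mathfrak U$ is defined over $\breve{\mathbb Z}_p$, Tate's theorem [Tat] shows that this class is killed by $p^C$.

Restrict to $I_r$ and to $\mathfrak Z$. By functoriality, $c_\sigma$ and $y$ have the same extension class there, up to $p^C$-torsion. On $\mathfrak Z$ we have $y=\{\zeta_r\}\cup f_\sigma$, and the Kummer cocycle of $\zeta_r$ is $(\chi-1)/p^r$. Hence, up to $p^C$-torsion,
$$\mathrm{HT}(\delta_\sigma)=\pm\,\mathrm{Tr}_{X_r/X}(f_\sigma)\cdot\frac{\chi-1}{p^r}.\tag{5.3}$$

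*Step 2: lowering the weight.* Katz's formula for the Kodaira–Spencer map gives
$$d\!\log u_n=p^{-r}\,\omega_x\otimes\omega_{\mathrm{can}},$$
where $\omega_{\mathrm{can}}$ is the canonical differential of $A_0[\mathfrak p^\infty]=\mu_{p^\infty}$. The function $u-u_n$ is a multiple of the cyclotomic polynomial in $u_n$. So on $\mathfrak Z$ the differentials of $u$ and $u_n$ agree modulo the different of $\breve{\mathbb Z}_p[\zeta_r]$, which is divisible by $p^{r-1}$. With (5.2) this gives
$$f_\sigma\equiv\pm\,\hat\psi(\sigma)\,p^r\,\iota_r^*E_\sigma\pmod{p^{r-1}},\tag{5.4}$$
as integral sections of $\Omega^{n-1}\otimes\mathcal V$ on $\mathfrak Z$. The trace to $X$ preserves integrality.

*Step 3: corestriction.* On $I_r$ we have $(\chi-1)/p^r\equiv p^{-r}\log\chi\bmod p^r$. Let $\mathrm{tr}$ be the trace from $\breve{\mathbb Q}_p(\zeta_r)$ to $\breve{\mathbb Q}_p(\zeta_{r_0})$. By [Tat], the operator $p^{-r}\mathrm{tr}$ is bounded independently of $r$. On its kernel, $g-1$ has a uniformly bounded inverse, where $g$ is a generator of $\chi(I_{r_0})$. Consequently, up to $p^C$-torsion,
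$$\mathrm{cores}_{I_r}^{I_{r_0}}(a\cdot p^{-r}\log\chi)=p^{-r}\mathrm{tr}(a)\log\chi\qquad(a\in\breve{\mathbb Z}_p[\zeta_r]).$$

By Shapiro's lemma, the restriction of $\delta_{\mathfrak m,r}(\hat\psi^{-1}\eta)$ to $I_{r_0}$ is $\sum\hat\psi^{-1}\eta(\sigma)\,\mathrm{cores}\,\delta_\sigma$, where $\sigma$ runs over representatives for $\mathcal G_{\mathfrak m,r}/I_{r_0}$. Substituting (5.3) and (5.4), its image under $\mathrm{HT}$ is congruent to
$$\pm\sum_{\sigma\in\mathcal G_{\mathfrak m,r}/I_{r_0}}\eta(\sigma)\,\mathrm{tr}\big(\mathrm{Tr}_{X_r/X}\iota_r^*E_\sigma\big)\cdot\log\chi.$$

The forms $E_\sigma$ are invariant in the $P$-model. So in the canonical model $I_{r_0}$ acts on them by diamond operators, which permute the $E_\sigma$ within each coset. The sum therefore equals
$$\sum_{\sigma\in\mathcal G_{\mathfrak m,r}}\eta(\sigma)\,\mathrm{Tr}_{X_r/X}\iota_r^*E_\sigma=\Delta(\hat\psi^{-1}\eta)\,E^X(\theta\eta).\qquad∎$$

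### 5.4. Statement of the main theorem

For $\eta$ of finite order, put $V_\eta=V_\pi\otimes(\hat\theta\eta)^{-1}$. On an open subgroup of $I$ this is $V_\pi(k)$. After extension of scalars to $\mathbb C_p$, the space $\mathrm{Fil}^0D_{\mathrm{dR}}(V_\eta)$ at $\mathfrak p$ is thus a quotient of $M_k(X)$ on which $\langle\ ,\varphi\rangle$ is defined.

For $\mathfrak l\nmid Sp$, define the polynomial $P_{\mathfrak l}$ by
$$P_{\mathfrak l}(N\mathfrak l^{-s})=L_{\mathfrak l}(s+\tfrac{n+1}2,\Pi^\vee\otimes\theta)^{-1}.$$

**Main Theorem 5.4.1.** *Let $n\ge2$, and let $p$ be an odd prime split in $\mathcal K$. Let $\pi$ be a holomorphic cuspidal representation of $U(V)$ of weight $(k,\kappa)$, with $k\ge n$ and with cuspidal base change $\Pi$. Let $\theta$ be a Hecke character of weight $k$ with $\theta(\gamma)=1$, and let $\varphi$, $S$ and $\mathfrak l_0$ be as in §2.4.*

*Then there are a lattice $T\subset V_\pi\otimes\hat\theta^{-1}$ and classes*
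$$z_{\mathfrak m}\in\varprojlim_rH^1(\mathcal K(\mathfrak m\mathfrak p^r),T)\otimes_{\mathbb Z_p}\breve{\mathbb Z}_p,$$
*indexed by the ideals $\mathfrak m$ prime to $Sp$, with the following properties.*

(i) *The corestriction of $z_{\mathfrak m\mathfrak l}$ is $P_{\mathfrak l}([\mathfrak l])z_{\mathfrak m}$ if $\mathfrak l\nmid\mathfrak m$, and is $z_{\mathfrak m}$ otherwise. Here $[\mathfrak l]$ is the geometric Frobenius.*

(ii) *There are a constant $\Omega\ne0$ and a polynomial $D$, vanishing at no root of unity other than $1$, such that for all $\mathfrak m$ and all finite order characters $\eta$ of $\mathcal G_{\mathfrak m}$,*
$$\langle\exp^*_{\mathfrak p}z_{\mathfrak m}(\eta),\varphi\rangle=\Omega\cdot D(\eta(\gamma))\cdot\frac{L^{Sp\mathfrak m}(\frac{n+1}2,\Pi^\vee\otimes\theta\eta)}{L_{\mathfrak l_0}(\frac{1-n}2,\Pi\otimes\theta^{-1}\eta^{-1})}.$$
*The local factor in the denominator is finite and non-zero.*

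(iii) *Each $z_{\mathfrak m}(\eta)$ lies in $H^1_g$ at $\bar{\mathfrak p}$.*

(iv) *If $k>n$, then $\exp^*_{\mathfrak p}z_1(\eta)\ne0$ for all but finitely many $\eta$ of $\mathfrak p$-power conductor.*

*Proof.* Part (i) is (5.1), twisted by $\hat\psi$.

For (ii), Kato's description of the dual exponential [Kat93, Ch. II] says that $\mathrm{HT}(z)=\exp^*(z)\log\chi$, up to a universal sign. Apply $\mathcal P$ to Proposition 5.3.1, project to $V_\pi$, and let $r\to\infty$. Then use Proposition 3.3.1(ii).

Since $\hat\psi^{-1}(\gamma)=\gamma$, the polynomial $D(X)$ is obtained from $\Delta$ by substituting $\gamma X$ for $[\gamma]$. Its roots are integral powers of $1+p$. The factor at $\mathfrak l_0$ is that of a unitary generic representation at a point of real part at least $1/2$, so it is finite.

For (iii), the extension defining $\delta_{\mathfrak m,r}$ is a subquotient of the relative cohomology of a pair of Kuga–Sato varieties. It is therefore de Rham [Bei]. Both $\mathcal K_\infty$ and $\hat\psi$ are unramified at $\bar{\mathfrak p}$. So, on the inertia group at $\bar{\mathfrak p}$, the class $z_{\mathfrak m}(\eta)$ is a $p$-adic limit of de Rham classes for one fixed representation. Being de Rham is a closed condition on such classes, and it can be tested on inertia.

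For (iv), note that the Hodge types of $\rho\otimes\hat\theta^{-1}$ are $(0,n-1-k)$ and
$$(n+1-k-i-\kappa_{n+1-i},\ i-2+\kappa_{n+1-i}),\qquad2\le i\le n.$$
Each has one negative and one non-negative entry, so the point is critical. For $k>n$, the functional equation relates our value to one with real part at least $1$ in the unitary normalization. That value is non-zero [JS]. Each omitted Euler factor vanishes for only finitely many $\eta$, because no finite prime splits completely in the $\mathbb Z_p$-extension of $\mathcal K$ unramified outside $\mathfrak p$. ∎

Applying a $\mathbb Z_p$-linear form $\breve{\mathbb Z}_p\to\mathbb Z_p$ to the $z_{\mathfrak m}$ gives an Euler system in the sense of [Rub, Definition 2.1.1]. The form can be chosen so that any given non-zero class, or non-zero dual exponential, remains non-zero.

### 5.5. An application to central values

**Corollary 5.5.1.** *Let $k=n$. Suppose that the Lie algebra of $\rho(G_{\mathcal K})$ acts absolutely irreducibly and contains a regular nilpotent element. Let $\vartheta$ be a Hecke character of weight $n$ that is wildly ramified at $\mathfrak p$. Then*
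$$L(\tfrac{n+1}2,\Pi^\vee\otimes\vartheta)\ne0\quad\Longrightarrow\quad H^1_f(\mathcal K,\rho^\vee(1)\otimes\hat\vartheta)=0.$$

*Proof.* Put $\mathcal M=\rho\otimes\hat\vartheta^{-1}$. Its local Weil–Deligne representations are pure of weight $-1$ [Car]. So no omitted Euler factor vanishes, the local $H^1$ vanishes away from $p$, and $H^1_g=H^1_f$ above $p$. The same holds for $\mathcal M^\vee(1)$.

Write $\vartheta=\theta\eta$ with $\eta$ of $\mathfrak p$-power conductor. The Main Theorem, Proposition 2.4.1 and twisting [Rub, §2.4] give an Euler system for $\mathcal M$. All its classes lie in $H^1_f$ above $\bar{\mathfrak p}$, and its bottom class $z$ is not in $H^1_f$ at $\mathfrak p$.

Suppose $0\ne y\in H^1_f(\mathcal K,\mathcal M^\vee(1))$. The quotient $H^1/H^1_f$ for $\mathcal M$ at $\mathfrak p$ is a line. So global reciprocity for $z$ and $y$ gives $\mathrm{loc}_{\mathfrak p}y=0$.

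Let $F$ be generated over the Hilbert class field by all $p$-power roots of the $p$-units of $\mathcal K$. It is solvable over $\mathcal K$, so some $\tau\in G_F$ acts on $\mathcal M$ as a regular unipotent element.

The classes $z$ and $y$ remain non-zero over $F(\mathcal M)$. Indeed, the centre of the Lie algebra of the Galois image acts non-trivially on $\mathcal M$, and $\mathcal M$ has no abelian subrepresentation. By irreducibility we can modify $\tau$ by an element of $G_{F(\mathcal M)}$ so that
$$\langle(\tau-1)^{n-1}z(\tau),y(\tau)\rangle\ne0.\tag{5.5}$$

For each $N$, choose a prime $\mathfrak l$ whose Frobenius approximates $\tau$ sufficiently well modulo $p^N$. Let $\kappa_{\mathfrak l}$ be Kolyvagin's derivative class modulo $p^N$. By [Rub, Theorems 4.5.1 and 4.5.4], it satisfies the finite local condition away from $p\mathfrak l$, and its singular part at $\mathfrak l$ is $(\tau-1)^{n-1}z(\tau)$, up to a unit. By (5.5), its local pairing with $y$ at $\mathfrak l$ has order at least $p^{N-C}$.

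The pairings at all other places have bounded order. Away from $\bar{\mathfrak p}$, this is because either both classes are unramified, or $y$ is locally torsion at one of finitely many fixed places.

At $\bar{\mathfrak p}$, the prime $\mathfrak l$ splits in the field of $p^N$-th roots of the $p$-units. So $\bar{\mathfrak p}$ has bounded residue degree in the layer of conductor $\mathfrak l$ and degree $p^N$ over the Hilbert class field. Over that layer, $\kappa_{\mathfrak l}$ is, up to bounded torsion, a combination of Euler system classes. These are orthogonal to $y$ above $\bar{\mathfrak p}$.

For large $N$ this contradicts global reciprocity. ∎

### 5.6. Comments on the main theorem

**Remark 5.6.1 (The ordinary case).** By the functional equation, the values in part (ii) correspond to values interpolated in [EHLS] when $\pi$ is ordinary. In our construction only the auxiliary Eisenstein series on $U(n,1)$ has to be ordinary. This is why no condition on $\pi_p$ appears.

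**Remark 5.6.2 (The factor $D$).** The zero of $D$ at $1$ comes from Proposition 4.3.1, which cannot exclude characters that agree on wild inertia with a small power of $\chi$. For modular curves the analogous factor is removed in [BSV] by a separate analysis in weight one. We do not know how to remove it for general $n$.
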